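# The computational threshold of robust subspace recovery with Gaussian outliers

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines how many inliers a polynomial-time algorithm needs to find a hyperplane, or a subspace of any fixed codimension, hidden among Gaussian outliers. With $n$ points in dimension $d$, exhaustive search needs order $d$ inliers, while spectral methods need order $\sqrt{nd}$. We prove that $\sqrt{nd}$ is the threshold for all efficient algorithms, up to a factor $d^{\varepsilon}$ and at every inverse polynomial noise level. The only assumption is subexponential hardness of learning with errors (LWE), which follows from subexponential quantum hardness of worst-case lattice problems. The reduction averages periodic Gaussian densities over a random period, so that a single layer survives. It then corrects the remainder until a random rotation can hide it. The same argument shows that any bounded, centered, fixed-dimensional component of weight $\alpha$ takes about $d/\alpha^2$ observations to detect efficiently.

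## 1 Introduction

Fitting a subspace to data that consist mostly of outliers is a classical problem in robust statistics and computer vision [8]. It is known as robust subspace recovery; see [14] for a survey. Hyperplanes are a central case, arising in point cloud analysis, multiple view geometry and system identification [22]. They are also the case in which random sampling methods such as RANSAC take time exponential in the dimension.

The standard benchmark is the haystack model [15]. One observes $n$ points in $\mathbb R^d$. Of these, $m$ inliers are Gaussian on an unknown subspace, and the others are Gaussian on the whole space. Nonconvex methods tolerate any fixed proportion of outliers once $n$ is large [16], and so do list-decoding algorithms [1, 18]. Dual principal component pursuit tolerates a number of outliers quadratic in $m$, of order $m^2/(d\log d)^2$ for a hyperplane [22]. The sample covariance matrix starts to reveal a hyperplane at $m\asymp\sqrt{nd}$. Yet order $d$ inliers already determine it. For $n=d^3$, this is the difference between $d^2$ and $d$ inliers.

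To our knowledge, it has remained open whether this gap is inherent. The known hardness results use worst-case point sets [10, 12] and do not apply to random outliers. Lower bounds for restricted classes of algorithms would not settle the matter either: Jia and Vijayaraghavan [11] exhibit a subspace recovery problem on which the low-degree method gives the wrong prediction. A reduction is needed. Tight reductions for polynomial gaps of this kind usually start from another planted problem, such as planted clique [2, 4], whose hardness is itself an average-case conjecture.

We show that the gap is inherent, and we derive it from an assumption backed by worst-case hardness.

### 1.1 Our contributions and related work

The closest results are those of Bruna et al. [5] and Gupte et al. [9]. They show, under lattice assumptions, that a Gaussian restricted to many parallel, equally spaced layers cannot be told apart from a standard Gaussian. If the central layer is viewed as the inliers, this gives hardness with highly structured outliers. That hardness persists at every polynomial sample size. The haystack model becomes easy once $m\gg\sqrt{nd}$, so its hardness must depend on the sample size.

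We split the haystack density into two parts. The first is an average of layered densities over a random spacing. It contains the inliers, and it is hidden computationally. The second is smooth, and it is hidden statistically. The two arguments cannot simply be combined, because both parts involve the same unknown subspace. Our main step is to simulate the smooth part without knowing that subspace, up to an error that is undetectable even by an observer who knows it.

Several ingredients come from earlier work. We use the hardness of LWE with sparse secrets and the Gaussian preimage sampling step of [9]. Turning sparse parities into products of functions of Gaussian coordinates is in the spirit of [13]. Our second moment bound uses the Hermite correlation inequality familiar from [7]. Multiplying a noisy equation by a random unit is folklore, and our averaging identity is an elementary relative of Siegel's mean value theorem [20]. Compton and Schramm [6] study an analogous gap in regression and give a statistical query lower bound. Our upper bound, which is routine, uses a truncated residual update similar to theirs.

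Our results are as follows. (a) With at most $d^{-\varepsilon}\sqrt{nd}$ expected inliers, the haystack model is computationally indistinguishable from pure noise. (b) In that range, no efficient estimator is even correlated with the normal space. (c) With $d^{\varepsilon}\sqrt{nd}$ inliers and small noise, an efficient method finds all inliers. (d) The lower bound holds for every bounded centered component of fixed dimension.

Section 2 states the model and the results. Section 3 describes the reduction. Section 4 gives extensions, and Section 5 discusses limitations. Proofs not given in the text are in the Supplementary Material.

## 2 Model for a single hidden subspace

Fix an integer $c\ge1$, the codimension, and constants $\varepsilon\in(0,1/2)$ and $A\ge2$. Throughout, $d\to\infty$ and

$$d\le n\le d^A,\qquad d^{-A}\le\delta\le1/2 .$$

Let $V$ be a uniformly random $d\times c$ matrix with orthonormal columns, and let $P=VV^\top$. The hidden subspace is the kernel of $P$. The observations are

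$$X_i=(I-P)G_i+Vt_i,\qquad G_i\sim N(0,I_d),\qquad i=1,\dots,n,\tag{1}$$

where $V$, the $G_i$ and the sequence $(t_i)$ are independent.

In the *haystack model with $m$ inliers*, a uniformly random set of $m$ indices has $t_i\sim N(0,\delta^2I_c)$, and the other indices have $t_i\sim N(0,I_c)$, independently. Thus $\delta$ is the noise level of the inliers.

In the *mixture model*, the $t_i$ are i.i.d. with law

$$(1-\alpha)\,N(0,I_c)+\alpha\,\big(\mu*N(0,\delta^2I_c)\big).\tag{2}$$

Here $\mu$ is any mean-zero distribution on the ball of radius $A$ in $\mathbb R^c$, and it may depend on $d$. When $\mu$ is the point mass at zero, this is the haystack model with a Binomial$(n,\alpha)$ number of inliers.

An algorithm is *efficient* if it is a randomized circuit of size $d^{O(1)}$. It may depend on all parameters of the model except $V$. A quantity is *negligible* if it is eventually smaller than every negative power of $d$.

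### 2.1 Theory

An LWE sample with modulus $q$, secret $s\in\mathbb Z^\ell$ and width $\sigma$ is a pair $(a,\langle a,s\rangle+e \bmod q)$. Here $a$ is uniform on $\mathbb Z_q^\ell$, and $e$ is an independent integer with $\mathbb P(e=x)\propto\exp(-\pi x^2/\sigma^2)$.

**Assumption 1.** *There is $\nu\in(1/2,1)$ such that the following holds for every constant $C$, all large $\ell$, every prime $q\le\ell^C$ and every $\sigma\ge\ell/2$. No circuit of size $2^{\ell^\nu}$ distinguishes LWE samples with a uniform secret in $\mathbb Z_q^\ell$ from uniform pairs with advantage $2^{-\ell^\nu}$.*

This is the usual subexponential LWE assumption with polynomial modulus. It is believed to hold for every $\nu<1$; see [9, Section 1.1]. By Regev's reduction [19] and randomized rounding [17], it holds unless quantum circuits of size $2^{O(\ell^\nu)}$ approximate the length of the shortest vector of every $\ell$-dimensional lattice within a polynomial factor, for infinitely many $\ell$.

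**Theorem 1.** *Suppose that Assumption 1 holds and $\alpha\le d^{-\varepsilon}\sqrt{d/n}$. Let $\mathbb P_1$ be the law of $(X_1,\dots,X_n)$ in the mixture model, and let $\mathbb P_0=N(0,I_d)^{\otimes n}$. Then every efficient test $\mathcal T$ satisfies*

$$\mathbb P_1(\mathcal T=1)-\mathbb P_0(\mathcal T=1)\to0 .$$

The bound on $\alpha$ does not involve $\delta$. Making the inliers more precise by any polynomial factor therefore does not move the computational threshold.

We next turn to estimation. An estimate of the subspace yields an estimate of a normal vector, so it is enough to rule out the latter.

**Corollary 1.** *Suppose that Assumption 1 holds. In the haystack model with $m\le d^{-\varepsilon}\sqrt{nd}$ inliers, every efficiently computable unit vector $\hat u$ satisfies $\|P\hat u\|\to0$ in probability.*

The following unconditional statement shows that Corollary 1 is tight, and that the obstacle is computational.

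**Proposition 1.** *In the haystack model with $\delta\le n^{-6}$, the following hold with probability tending to one.*

*(a) If $m\ge d^{\varepsilon}\sqrt{nd}$, an efficient algorithm returns exactly the set of inliers.*

*(b) If $m\ge3d$, exhaustive search returns a unit vector $\hat u$ with $\|(I-P)\hat u\|\le\delta^{1/4}$.*

## 3 Reduction from learning with errors

### 3.1 Equations that are occasionally exact

Fix $\vartheta\in(1/\nu,2)$ and set

$$L=\log d,\qquad \eta=\frac{\varepsilon}{2c+11},\qquad k=\lceil d^\eta\rceil,\qquad D=\lceil L^{\vartheta/2}\rceil .$$

Let $\mathcal S$ be the set of vectors in $\{0,\pm1\}^k$ with exactly $D$ nonzero entries. Under Assumption 1, LWE remains hard when the secret is uniform on $\mathcal S$ (Lemma 1 below). Since $D=o(L)$, we have $C^D=d^{o(1)}$ for every constant $C$. This is where $\nu>1/2$ is used.

These LWE equations have only polylogarithmic precision, and we need polynomial precision. We obtain it by allowing most equations to be wrong.

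Write $\mathbb T=\mathbb R/\mathbb Z$. An *$s$-equation* is a pair $(a,b)\in\mathbb T^{k\times c}\times\mathbb T^c$ in which $a$ is uniform and

$$b=a^\top s+\xi .$$

Here $\xi$ is uniform on $(J^{-1}\mathbb Z/\mathbb Z)^c$ given a random positive integer $J$, and $(J,\xi)$ is independent of $a$. The equation is exact when $J=1$. A *null equation* is a uniform pair $(a,b)$.

**Proposition 2.** *There are a prime $q\le L^{O(1)}$ and an efficient randomized map, reading $O(L)$ pairs in $\mathbb Z_q^k\times\mathbb Z_q$, with the following properties up to negligible total variation error.*

*(a) If the inputs are LWE samples with secret $s\in\mathcal S$ and width at most $L^3$, the output is $(a,b+\zeta)$, where $(a,b)$ is an $s$-equation and $\|\zeta\|_\infty\le d^{-3A}$. The law of $J$ is explicit and does not depend on $s$. It satisfies $J\le d^{O(1)}$ and $\kappa:=\mathbb P(J=1)\ge d^{-\eta}$.*

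*(b) If the inputs are uniform, the output has the same form with $(a,b)$ a null equation.*

### 3.2 Splitting the target density

We first generate observations in a small space. Put

$$r=d^{-\eta},\qquad \rho=\sqrt{1-r^2},\qquad \tau=r/\sqrt D,\qquad w=(\rho,\tau s)\in\mathbb R^{k+1}.$$

The unit vector $w$ is unknown to the reduction, but it is close to the first coordinate axis. For $Z\in\mathbb R^{(k+1)\times c}$, write

$$t=Z^\top w,\qquad Z_\perp=Z-wt^\top .$$

Let $\varphi$ denote the standard Gaussian density in the relevant dimension, and let $\|\cdot\|_2$ be the norm of $L^2(\varphi)$. Write the density of (2) as $\varphi(t)F(t)$, and note that $F\ge1-\alpha$. Our target is the density $\varphi(Z)F(t)$.

**Proposition 3.** *We can write*

$$F=\beta H+(1-\beta)+f,\qquad f(t)=\mathbb E\big[\chi e^{i\langle\omega,t\rangle}\big],\tag{3}$$

*where $\beta\ge0$ is known, $(\chi,\omega)\in\mathbb C\times\mathbb R^c$ can be sampled efficiently, and*

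$$\beta,\ |\chi|\le\alpha\,d^{(c+1)\eta+o(1)} .$$

*The projection of $f$ on affine functions is negligible. An efficient map turns an $s$-equation into a matrix with density $\varphi(Z)H(t)$, and a null equation into a matrix with density $\varphi(Z)$. Its total variation error is $O(n^{-2})$, even in the presence of the perturbation $\zeta$.*

It remains to simulate the exponentials in (3). We reproduce them only to first order in $Z_\perp$. Let $\Pi$ be the orthogonal projection of $L^2(\varphi)$ on the functions that are affine in $Z_\perp$ for each fixed $t$. Let $\Pi_1$ be the projection on linear functions of $t$.

**Proposition 4.** *For every $\omega\in\mathbb R^c$ there is a function $T_\omega$ such that, uniformly in $\omega$,*

$$|T_\omega(Z)|\le d^{2\eta+o(1)}\big(k+\|Z\|_F^2\big),\qquad \big\|\Pi T_\omega-(I-\Pi_1)e^{i\langle\omega,t\rangle}\big\|_2\le n^{-2}.\tag{4}$$

*(a) If $|\omega|\le1/\tau$, then $T_\omega$ does not depend on $s$ and can be computed efficiently. It has mean $e^{-|\omega|^2/2}$ and is orthogonal to all linear functions of $Z$.*

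*(b) If $|\omega|>1/\tau$, an efficient map turns an equation into a pair $(Z,W)$ with $Z\sim\varphi$ and $|W|\le d^{\eta+o(1)}$. For an $s$-equation, $\mathbb E[W\mid Z]=T_\omega(Z)$. For a null equation, $\mathbb E[W\mid Z]=0$. The perturbation $\zeta$ leaves $Z$ unchanged and changes $W$ by at most $2\pi|W|d^{-3A}$.*

### 3.3 How to generate the observations

Algorithm 1 produces the term $\beta H$ by mixing, and the rest of (3) by rejection sampling.

> **Algorithm 1: Generation of the sample**
>
> **Input:** a stream of independent equations. **Output:** $X_1,\dots,X_n$.
>
> 1. For $i=1,\dots,n$, with probability $\beta$ generate $Z_i$ by the map of Proposition 3. Otherwise repeat the following until acceptance, at most $\lceil L^2\rceil$ times.
>    - Draw $(\chi,\omega)$.
>    - If $|\omega|\le1/\tau$, draw $Z\sim\varphi$ and set $W=T_\omega(Z)$. If not, obtain $(Z,W)$ from a fresh equation by Proposition 4(b).
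>    - Accept $Z_i=Z$ with probability
>    $$\frac12+\frac{\operatorname{Re}(\chi W)\,\mathbf 1\{\|Z\|_\infty\le L\}}{2(1-\beta)} .$$
>
>    If nothing is accepted, set $Z_i=0$.
> 2. Extend the $c(k+1)$ entries of each $Z_i$ to a vector in $\mathbb R^d$ with independent standard Gaussians.
> 3. Apply one uniformly random orthogonal matrix to all $n$ vectors.

We describe the algorithm in real arithmetic. All of its steps can be carried out to any inverse polynomial accuracy by circuits of polynomial size, with $\mu$ and the fixed smooth functions below tabulated on a grid. This accuracy suffices, because both target laws are smooth at scale $\delta$.

### 3.4 Correctness: the error is hidden by the rotation

Put $\Lambda=d^{(c+5)\eta}$. By the choice of $\eta$,

$$\alpha\Lambda\le d^{-\varepsilon/2},\qquad nk(\alpha\Lambda)^2=O(d^{1-\varepsilon}).\tag{5}$$

**Proposition 5.** *Up to an $L^1$ error $O(n^{-2})$, each $Z_i$ has the following density.*

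*(a) With $s$-equations, it is $\varphi(Z)\{F(t)+M(Z)\}$, where $\Pi M=0$ and $\|M\|_2\le\alpha\Lambda$.*

*(b) With null equations, it is $\varphi(Z)\{1+M_0(Z)\}$, where $M_0$ is orthogonal to affine functions and $\|M_0\|_2\le\alpha\Lambda$.*

*Proof.* On $\{\|Z\|_\infty\le L\}$ we have $|\chi W|\le\alpha d^{(c+4)\eta+o(1)}=o(1)$. The acceptance probabilities are therefore valid, and the chance that nothing is accepted is negligible. Removing $\zeta$ changes the law of $Z_i$ by $O(n^{-2})$, so we set $\zeta=0$.

Define
$$g=\operatorname{Re}\mathbb E[\chi T_\omega],\qquad g_0=\operatorname{Re}\mathbb E\big[\chi T_\omega\mathbf 1\{|\omega|\le1/\tau\}\big].$$
By (4), both have norm at most $\alpha\Lambda$, and truncating them to $\{\|Z\|_\infty\le L\}$ has a negligible effect in $L^1(\varphi)$.

For (a), equations (3) and (4) give $\Pi g=f-\Pi_1f+O(n^{-2})=f+O(n^{-2})$ in $L^2(\varphi)$. In particular, $g$ has mean $O(n^{-2})$. The rejection step thus has density $\varphi\{1+g/(1-\beta)\}$, up to $O(n^{-2})$. Mixing the two branches gives
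$$\varphi\{\beta H+1-\beta+g\}=\varphi\{F+g-f\}.$$
The claim follows with $M=(I-\Pi)g$.

For (b), the function $g_0$ is orthogonal to linear functions by Proposition 4(a). Its mean differs negligibly from $\mathbb E[\chi e^{-|\omega|^2/2}]$, which is the mean of $f$ and is itself negligible. The same computation gives the density $\varphi\{1+g_0\}$. We take $M_0$ to be $g_0$ minus its mean. ∎

The error $M$ is too large to be ignored one observation at a time. However, it has Hermite degree at least two in $Z_\perp$, and Step 3 sends $Z_\perp$ to a random subspace. The next result shows that this is enough.

**Proposition 6.** *Let $c'\in\{0,c\}$ and $d'=d-c'$, and write points of $\mathbb R^d$ as $(t,x)\in\mathbb R^{c'}\times\mathbb R^{d'}$. Let $\varphi F$ be a probability density on $\mathbb R^{c'}$ with $F\ge1/2$. Let $M(t,y)$, $y\in\mathbb R^{k'}$, be real and orthogonal to affine functions of $y$ for each $t$. Let $\Theta$ be a uniformly random $d'\times k'$ matrix with orthonormal columns. If $nk'\|M\|_2^2=o(d)$, then*

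$$\Big\|\mathbb E_\Theta\big[\varphi(t,x)\{F(t)+M(t,\Theta^\top x)\}\big]^{\otimes n}-\big[\varphi(t,x)F(t)\big]^{\otimes n}\Big\|_{L^1}\to0 .$$

## 4 Extensions

All lower bounds in this section are under Assumption 1.

***Points on the sphere.*** Some analyses, including [22], take outliers uniform on the sphere and inliers uniform on a subsphere. The noisy version of that model is obtained by normalizing the observations (1). Normalization is efficient, so Corollary 1 applies to it.

***Exact inliers recorded with finite precision.*** Suppose that $\delta=0$ and all coordinates are rounded to multiples of $d^{-A}$. Couple these data with the model at noise level $\delta'=d^{-2A-3}$. With probability tending to one, no coordinate moves by more than $\delta'L$. The chance that some coordinate is that close to a rounding boundary is $O(nd\,\delta'Ld^A)+o(1)=o(1)$. Hence Corollary 1, with a larger value of $A$, covers exact inliers recorded with $O(\log d)$ bits.

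***Mixtures of two Gaussians.*** Consider $(1-\alpha)N(0,I)+\alpha N(0,I-(1-\delta^2)vv^\top)$, with $v$ an unknown unit vector and $\delta\le n^{-6}$. By Proposition 1(b), $v$ can be estimated consistently once $n\ge4d/\alpha$. No efficient estimator achieves this for $n\le d^{1-\varepsilon}/\alpha^2$. A polynomial gap based on worst-case hardness therefore arises with only two components.

***Rare non-Gaussian components.*** With a general $\mu$, Theorem 1 is a statement about non-Gaussian component analysis [3]. It covers, for instance, small clusters placed symmetrically about the origin, or points near a circle in a hidden plane. Suppose that the covariance of $\mu*N(0,\delta^2I_c)$ is bounded away from $I_c$. Then the operator norm of the sample covariance minus $I_d$ detects the component as soon as $\alpha\gg\sqrt{d/n}$. For every such component, this test is optimal among efficient tests up to a factor $d^\varepsilon$.

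## 5 Discussion

We have located the computational threshold of the haystack model in fixed codimension at $m=d^{o(1)}\sqrt{nd}$, assuming LWE. Equivalently, efficient algorithms tolerate about $m^2/d$ outliers and no more. In particular, the quadratic dependence on $m$ found in [22] cannot be improved.

Three questions remain. First, the factor $d^\varepsilon$ comes from the simulation error, and we do not identify the constant at the threshold. Second, our losses grow exponentially with the codimension, so the proof does not cover codimensions that grow like a power of $d$. Third, we do not treat exactly noiseless inliers given with unlimited precision. That case may differ, since lattice basis reduction solves some noiseless problems whose noisy versions are hard [21].

---

# SUPPLEMENTARY MATERIAL

Constants may depend on $c,\varepsilon,A,\nu$, and $d$ is taken large enough.

## S1 Auxiliary lemmas for the proof of Theorem 1

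Call a distribution of samples *pseudorandom* if no circuit of size $d^{O(1)}$ distinguishes polynomially many of them from uniform samples with non-negligible advantage.

**Lemma 1** ([9], Section 4, Corollary 4, with security parameter $d$). *Let $q$ be prime, $1<D<k$, and $q,k\le d^{O(1)}$. Suppose that $2^{-\ell}\log q$ is negligible, and that*

$$\frac{\sigma^2}{\log d}\to\infty,\qquad \frac{D\log_2(k/D)-(\ell+1)\log_2q}{\log d}\to\infty .$$

*Suppose that LWE modulo $q$ with a uniform secret is pseudorandom in dimensions $\ell$ and $\ell+1$, for widths $\sigma$ and $2\sigma$. Then LWE modulo $q$ with a secret uniform on $\mathcal S$ and width $2\sigma\sqrt{D+1}$ is pseudorandom.*

Let $\Delta_x$ be the point mass at $x$. For $\Gamma>0$ and an orthogonal $c\times c$ matrix $O$, define the measure

$$\mathcal C_{\Gamma,O}=\Gamma^{-c}\sum_{v\in\mathbb Z^c}\Delta_{Ov/\Gamma}.$$

By Poisson summation, as a distribution,

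$$\mathcal C_{\Gamma,O}=\sum_{v\in\mathbb Z^c}e^{2\pi i\Gamma\langle Ov,t\rangle}.\tag{6}$$

From now on, $O$ is uniformly random and $U$ is an independent variable with a fixed $C^\infty$ density supported on $[1/2,1]$.

**Lemma 2.** *We have $\mathbb E\,\mathcal C_{U,O}=\mathbb E[U^{-c}]\,\Delta_0+R(t)\,dt$, where $R-1$ is a Schwartz function.*

*Proof.* The term $v=0$ gives the point mass. Each $v\ne0$ contributes a smooth radial density supported on $|v|\le|t|\le2|v|$. The sum of these densities is locally finite, so $R$ is smooth.

Let $\Psi(t)=\mathbb E\exp(2\pi iU\langle Oe_1,t\rangle)$. This is the Fourier transform of a smooth compactly supported density, so it is a Schwartz function. By (6), away from the origin,
$$R(t)-1=\sum_{v\ne0}\Psi(|v|t).$$
On $|t|\ge1/2$, this series and all its derivatives converge uniformly and decay faster than any power of $|t|$. ∎

For the next lemma take $c=1$, and write $Z=(x_0,x)$ with $x\in\mathbb R^k$. Let $\mathrm{He}_j$ be the monic Hermite polynomials. The $j$th *chaos* is the span of the products $\prod_l\mathrm{He}_{j_l}(x_l)$ with $\sum_lj_l=j$. The *symbol* of such a product is the monomial $\prod_l y_l^{j_l}$. This correspondence extends linearly and commutes with rotations.

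**Lemma 3.** *The projection $\Pi$ preserves each chaos and commutes with multiplication by bounded functions of $t$. Let $Q$ belong to the $j$th chaos, with $j\ge1$.*

*(a) If the symbol of $Q$ has gradient $jw$ at $w$, then $\Pi Q=\mathrm{He}_j(t)$.*

*(b) If $Q$ does not depend on $x_0$, then $\|\Pi Q\|_2^2\le jr^{2(j-1)}\|Q\|_2^2$.*

*Proof.* Use an orthonormal basis whose first vector is $w$. Then $\Pi$ keeps exactly the Hermite products of degree at most one in the other coordinates. This proves the first assertions. The coefficients that are kept are determined by the gradient of the symbol at $w$. The symbol of $\mathrm{He}_j(t)$ is $\langle w,y\rangle^j$, which gives (a).

For (b), let $S$ be the symmetric tensor of the symbol, so that $\|Q\|_2^2=j!\,\|S\|_F^2$. The projection keeps the entries with at least $j-1$ indices along $w$. Their squared norm is at most $j\|S(w,\dots,w,\cdot)\|^2$. Since $S$ involves only the coordinates of $x$, we may replace $w$ by $(0,\tau s)$, which has norm $r$. ∎

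**Lemma 4.** *For every integer $N\ge1$ there is a constant $C_N$ with the following property. For each $\theta\ge1$ there is an explicit function $u_\theta$, orthogonal in $L^2(\varphi)$ to all polynomials of degree less than $N$, such that $\psi_\theta(x)=e^{i\theta x}\{1-u_\theta(x)\}$ satisfies*

$$\int\psi_\theta\varphi=0,\qquad|\psi_\theta|\le C_N,\qquad\psi_\theta(-x)=\overline{\psi_\theta(x)} .$$

*Proof.* Let $e_\theta$ be $e^{i\theta x}$ minus its projection in $L^2[-1,1]$ on polynomials of degree less than $N$. It is bounded on $[-1,1]$, uniformly in $\theta$, and $e_\theta(-x)=\overline{e_\theta(x)}$. The number $I_\theta=\int_{-1}^1|e_\theta|^2$ is positive and continuous in $\theta\ge1$. It tends to $2$ as $\theta\to\infty$, by the Riemann–Lebesgue lemma. Hence $\inf_{\theta\ge1}I_\theta>0$. Set

$$u_\theta(x)=\frac{e^{-\theta^2/2}\,\overline{e_\theta(x)}}{I_\theta\,\varphi(x)}\,\mathbf 1\{|x|\le1\}.$$

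Orthogonality, boundedness and symmetry are immediate. Finally, $\int e^{i\theta x}u_\theta\varphi=e^{-\theta^2/2}=\int e^{i\theta x}\varphi$. ∎

## S2 Proofs of the propositions in Section 3

### S2.1 Proof of Proposition 2

Let $C_0=\lceil6c(3A+1)/\eta\rceil$ and $B=\lceil L^5\rceil$. Choose a set $\mathcal P$ of $\lceil(3A+1)L/(C_0\log L)\rceil$ primes in $[L^{C_0},2L^{C_0}]$, and a prime $q\in[2L^{C_0},4L^{C_0}]$. The product $Q$ of the primes in $\mathcal P$ satisfies $d^{3A+1}\le Q\le d^{O(1)}$. We first treat LWE inputs.

*Step 1: passing to the torus.* Given a sample $(a,b)$ with error $e$, draw $g\sim N(0,L^2I_k)$ and $g_0\sim N(0,L^2D)$. Set $\tilde a=(a+g)/q$ and $\tilde b=(b+g_0)/q$ modulo one. Then

$$\tilde b=\langle\tilde a,s\rangle+\tilde e/q,\qquad\tilde e=e+g_0-\langle g,s\rangle .$$

Given $e$ and $g_0-\langle g,s\rangle$, the vector $g$ is Gaussian with covariance $L^2\{I-ss^\top/(2D)\}\succeq L^2I/2$. Its fractional part is therefore negligibly far from uniform. Since $a$ is uniform on $\mathbb Z_q^k$, the vector $\tilde a$ is equally close to uniform on $\mathbb T^k$. At negligible cost, we may assume that $\tilde a$ is uniform and independent of $\tilde e$, and that $|\tilde e|\le2L^4$.

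*Step 2: changing the modulus.* For $p\in\mathcal P$, write $p\tilde a=a'+y$ with $a'\in\{0,\dots,p-1\}^k$ and $y\in[0,1)^k$. These two vectors are independent and uniform. Let $b'=\lfloor p\tilde b\rfloor+u \bmod p$, where $u$ is uniform on $\{-B,\dots,B\}$. Then

$$b'=\langle a',s\rangle+\lfloor\langle y,s\rangle+p\tilde e/q\rfloor+u\pmod p .$$

The floor has absolute value at most $B$, and $p>2B$. Hence the total error is independent of $a'$, and it is zero modulo $p$ with probability exactly $1/(2B+1)$.

*Step 3: making nonzero errors uniform.* Stack $c$ independent such samples as $a'\in\mathbb F_p^{k\times c}$ and $b'=a'^\top s+e'$. Draw $G$ uniformly from $\mathrm{GL}_c(\mathbb F_p)$, and set $(a^{(p)},b^{(p)})=(a'G^\top,Gb')$.

The matrix $a^{(p)}$ is uniform and independent of $(G,e')$. The new error $Ge'$ is zero with probability $(2B+1)^{-c}$, and otherwise it is uniform on the nonzero vectors. Equivalently, it is set to zero with probability

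$$\kappa_p=\frac{(2B+1)^{-c}p^c-1}{p^c-1}\ge\tfrac12(2B+1)^{-c},$$

and otherwise it is drawn uniformly from $\mathbb F_p^c$.

*Step 4: combining the primes.* Use fresh samples for each $p$, draw $y'$ uniformly from $[0,1)^{k\times c}$, and return

$$\Big(\sum_{p\in\mathcal P}\frac{a^{(p)}}p+\frac{y'}Q,\ \ \sum_{p\in\mathcal P}\frac{b^{(p)}}p\Big)\pmod 1 .$$

By the Chinese remainder theorem, the first component $a$ is uniform. The second equals $a^\top s+\xi+\zeta$. Here $\xi$ is uniform on $(J^{-1}\mathbb Z/\mathbb Z)^c$, where $J$ is the product of the primes whose error was drawn uniformly, and $(J,\xi)$ is independent of $a$. Moreover, $\zeta=-y'^\top s/Q$, so $\|\zeta\|_\infty\le D/Q\le d^{-3A}$. Finally,

$$\kappa=\prod_{p\in\mathcal P}\kappa_p\ge\exp\{-(5c+o(1))(3A+1)L/C_0\}\ge d^{-\eta}.$$

With uniform inputs, the right-hand sides remain uniform and independent of the left-hand sides at every step, up to negligible error. The second output is then uniform on $(Q^{-1}\mathbb Z/\mathbb Z)^c$. It can be coupled within $1/Q$ of a uniform point of $\mathbb T^c$ that is independent of $a$. ∎

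### S2.2 Proof of Proposition 3

*The decomposition.* Completing the square in (2) gives $F=1-\alpha+\alpha Kh$, where

$$K=\Big(\frac{2\pi}{1-\delta^2}\Big)^{c/2}\int\exp\Big\{\frac{|y|^2}{2(1-\delta^2)}\Big\}\mu(dy)=O(1).$$

The function $h$ is the probability density of
$$t^\circ=\frac{Y}{1-\delta^2}+\frac{\delta}{\sqrt{1-\delta^2}}\,G .$$
Here $G\sim N(0,I_c)$, and $Y$ is independent with law $\mu$ tilted by the integrand in $K$.

Let $\gamma=L/\tau=d^{\eta+o(1)}$, and take $J,U,O,t^\circ$ independent. Define

$$H=\mathbb E[\mathcal C_{J\gamma U,O}]*h,\qquad\kappa_1=\gamma^{-c}\,\mathbb E[J^{-c}]\,\mathbb E[U^{-c}]\ge\kappa\gamma^{-c}.$$

Lemma 2 and a dilation give

$$H(t)=\kappa_1h(t)+\mathbb E\,R\big(J\gamma(t-t^\circ)\big).$$

Since $R-1$ is a Schwartz function, Fourier inversion gives $R(t)-1=\mathbb E[\chi_1e^{i\langle\omega_1,t\rangle}]$ for a fixed random pair $(\chi_1,\omega_1)$ with $\chi_1$ bounded. Put $\beta=\alpha K/\kappa_1$. Then (3) holds with

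$$f(t)=-\alpha-\beta\,\mathbb E\big[\chi_1e^{iJ\gamma\langle\omega_1,t-t^\circ\rangle}\big].$$

Thus we let $(\chi,\omega)$ be equally likely to be
$$(-2\alpha,\,0)\qquad\text{or}\qquad\big(-2\beta\chi_1e^{-iJ\gamma\langle\omega_1,t^\circ\rangle},\,J\gamma\omega_1\big).$$
The stated bounds on $\beta$ and $\chi$ follow.

Because $\mu$ has mean zero, $F-1$ is orthogonal to affine functions. By (6), $H-1$ is an average of Fourier series whose coefficients have modulus at most one. The frequency indexed by $v\ne0$ has length at least $\pi\gamma|v|$. The projection of $H-1$ on affine functions is therefore negligible, and so is that of $f=(F-1)-\beta(H-1)$.

*The sampler.* Given $(a,b)$, draw $U,O,t^\circ$. Put $\Gamma=\gamma U$ and $a_0=\Gamma O^\top t^\circ-b \bmod 1$. Draw a standard Gaussian matrix $Z'$, with rows indexed by $0,\dots,k$, conditioned entrywise on

$$\Gamma\rho\,Z'_{0l}=a_{0l},\qquad\Gamma\tau\,Z'_{jl}=a_{jl}\quad(j\ge1)\pmod 1 .\tag{7}$$

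Return $Z=Z'O^\top$.

The vector $\Gamma O^\top t^\circ$ has an independent Gaussian component of standard deviation at least $\delta$. Removing $\zeta$ therefore costs $O(d^{-3A}/\delta)=O(n^{-2})$ in total variation, and we set $\zeta=0$.

Condition on $U$ and $O$. For an $s$-equation, $(a_0,a)$ has density $h_1(a_0+a^\top s)$ on the torus, where $h_1$ is the density of $\Gamma O^\top t^\circ-\xi$ modulo one. Under $\varphi$, the left-hand sides of (7) have a joint density on the torus that is uniformly negligibly far from one, because $\Gamma\rho,\Gamma\tau\ge L/2$. Up to a negligible relative error, $Z'$ therefore has density $\varphi(Z')h_1(\Gamma Z'^\top w)$.

We have $Z'^\top w=O^\top t$, and

$$h_1(\Gamma O^\top t)=\mathbb E_J\sum_{v\in\mathbb Z^c}(J\Gamma)^{-c}\,h\Big(t+\frac{Ov}{J\Gamma}\Big).$$

Averaging over $U$ and $O$ gives $\varphi(Z)H(t)$. For a null equation, $(a_0,a)$ is uniform, and the same argument applies with $h_1=1$. ∎

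### S2.3 Proof of Proposition 4

Set $T_0=1$. For $\omega\ne0$, rotate the columns of $Z$ so that $\omega=\lambda e_1$, where $\lambda=|\omega|$. This preserves $\varphi$, $\Pi$ and $\Pi_1$. Our functions depend only on the first column, and the other columns are drawn from $\varphi$. We may therefore assume $c=1$ and write $Z=(x_0,x)$.

**Case $\lambda\le1/\tau$.** For $j\ge2$, let

$$Q_j=\rho^{-j}\Big\{\Big(1-\frac{jr^2}2\Big)\mathrm{He}_j(x_0)+\frac{j\rho^2}2\,\mathrm{He}_{j-2}(x_0)\big(\|x\|^2-k\big)\Big\}.$$

Its symbol is $\rho^{-j}\{(1-jr^2/2)y_0^j+(j\rho^2/2)y_0^{j-2}\|y\|^2\}$. At $w=(\rho,\tau s)$, the gradient in $y$ is $j\tau s$. The derivative in $y_0$ is

$$\frac j\rho\Big(1-\frac{jr^2}2\Big)+\frac{j(j-2)r^2}{2\rho}=\frac{j(1-r^2)}\rho=j\rho .$$

Lemma 3(a) gives $\Pi Q_j=\mathrm{He}_j(t)$. Define

$$T_\omega=e^{-\lambda^2/2}\Big\{1+\sum_{j\ge2}\frac{(i\lambda)^j}{j!}Q_j\Big\},$$

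a series that converges in $L^2(\varphi)$. Recall the generating function
$$\mathcal E_z(x)=\sum_{j\ge0}\frac{z^j}{j!}\mathrm{He}_j(x)=e^{zx-z^2/2}.$$
It shows that $\Pi T_\omega=(I-\Pi_1)e^{i\lambda t}$ exactly. The claims about the mean and about linear functions can be read from the series.

With $z=i\lambda/\rho$, summing the series gives

$$e^{\lambda^2/2}T_\omega=\mathcal E_z(x_0)\Big\{1-\frac{r^2}2(zx_0-z^2)\Big\}-\Big(1-\frac{r^2}2\Big)zx_0-\frac{\lambda^2}2\big(\|x\|^2-k\big)\int_0^1\mathcal E_{vz}(x_0)\,dv .$$

This expression does not involve $s$. Since $\lambda^2r^2\le D$ and $\rho^2\ge1/2$, for $0\le v\le1$ we have

$$e^{-\lambda^2/2}|\mathcal E_{vz}(x_0)|\le\exp\{\lambda^2r^2/(2\rho^2)\}\le e^D .$$

Hence $|T_\omega|\le Ce^D(1+\lambda^2)(k+\|Z\|_F^2)$. As $\lambda^2\le Dd^{2\eta}$, this proves (4).

**Case $\lambda>1/\tau$.** Let $\theta=\lambda\tau>1$ and $N=\lceil(2A+1)/\eta\rceil+1$. With the functions of Lemma 4, define

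$$T_\omega=e^{i\lambda\rho x_0}\prod_{j:s_j\ne0}\psi_\theta(s_jx_j)=e^{i\lambda t}(1+\Xi),\qquad\Xi=\prod_{j:s_j\ne0}\{1-u_\theta(s_jx_j)\}-1 .$$

Then $|T_\omega|\le C_N^D=d^{o(1)}$. The function $\Xi$ does not depend on $x_0$, and all its chaos components have degree at least $N$. By Lemma 3,

$$\|\Pi T_\omega-e^{i\lambda t}\|_2=\|\Pi\Xi\|_2\le\sqrt N\,r^{N-1}(C_N^D+1)\le d^{-2A-1+o(1)} .$$

Also, $\|\Pi_1e^{i\lambda t}\|_2=\lambda e^{-\lambda^2/2}$ is negligible. This proves (4).

For the sampler, let $(a,b)\in\mathbb T^k\times\mathbb T$ be the first component of an equation. Draw $x_0\sim N(0,1)$. Independently for $j=1,\dots,k$, draw $x_j$ from

$$p(x\mid a_j)=\varphi(x)\Big\{1+C_N^{-1}\operatorname{Re}\big(\psi_\theta(x)e^{-2\pi ia_j}\big)\Big\},$$

which is a probability density by Lemma 4. Set

$$W=\kappa^{-1}(2C_N)^D\,e^{2\pi ib}\,e^{i\lambda\rho x_0},$$

so that $|W|\le d^{\eta+o(1)}$. By the symmetry of $\psi_\theta$,

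$$\int_{\mathbb T}e^{2\pi is_ja_j}p(x\mid a_j)\,da_j=\begin{cases}\varphi(x),&s_j=0,\\ \varphi(x)\,\psi_\theta(s_jx)/(2C_N),&s_j=\pm1.\end{cases}$$

The first line shows that $Z\sim\varphi$. For an $s$-equation, $\mathbb E[e^{2\pi ib}\mid a]=\kappa e^{2\pi i\langle a,s\rangle}$, because the $J$th roots of unity average to zero when $J>1$. Hence $\mathbb E[W\mid Z]=T_\omega(Z)$. For a null equation, $\mathbb E[e^{2\pi ib}\mid a]=0$. The claim about $\zeta$ holds because $b$ enters only through the factor $e^{2\pi ib}$. ∎

### S2.4 Proof of Proposition 6

Write $M_\Theta=M(t,\Theta^\top x)$, and let $\Theta'$ be an independent copy of $\Theta$. Since $M$ has mean zero, the Cauchy–Schwarz inequality bounds the square of the $L^1$ distance by

$$\mathbb E_{\Theta,\Theta'}\Big(1+\int\frac{M_\Theta M_{\Theta'}}F\,\varphi\Big)^n-1 .\tag{8}$$

This does not require $F+M$ to be nonnegative.

The Gaussian vectors $\Theta^\top x$ and $\Theta'^\top x$ have cross-covariance $\Theta^\top\Theta'$. Let $\varrho$ be its operator norm. In the bases given by its singular value decomposition, distinct normalized Hermite products of the two vectors are uncorrelated. Matching products of degree $j$ have correlation at most $\varrho^j$. Only degrees $j\ge2$ occur in $M(t,\cdot)$. Integrating over $t$ and using $F\ge1/2$, we obtain

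$$\Big|\int\frac{M_\Theta M_{\Theta'}}F\,\varphi\Big|\le2\varrho^2\|M\|_2^2 .$$

A pair of $1/4$-nets and the spherical cap bound give $\mathbb P(\varrho>u)\le9^{2k'}e^{-d'u^2/8}$. Thus $d'\varrho^2/8$ is stochastically dominated by $2k'\log9$ plus a standard exponential variable. With $\iota=16n\|M\|_2^2/d'$, the quantity (8) is at most

$$\frac{\exp(2k'\iota\log9)}{1-\iota}-1 .$$

This tends to zero because $k'\iota\to0$. ∎

## S3 Proof of Theorem 1

Take $q$ from Proposition 2, and let $\ell=\sigma=\lceil L^\vartheta\rceil$. Since $\vartheta>1$, the modulus is polynomial in $\ell$ and $2^{-\ell}\log q$ is negligible. Since $\vartheta\nu>1$, the number $2^{\ell^\nu}$ exceeds every power of $d$. Assumption 1 therefore gives the pseudorandomness required in Lemma 1. Since $\vartheta<2$,

$$D\log_2(k/D)\asymp L^{1+\vartheta/2}\gg L^\vartheta\log L\asymp(\ell+1)\log_2q .$$

By Lemma 1, LWE with a secret uniform on $\mathcal S$ and width $2\sigma\sqrt{D+1}\le L^3$ is pseudorandom. We apply the map of Proposition 2, followed by Algorithm 1, to a stream of $O(nL^3)$ pairs.

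*LWE input.* Fix $s$. The matrices $Z_i$ are i.i.d. Their density is within $O(n^{-2})$ in $L^1$ of the possibly signed density in Proposition 5(a). By telescoping, the $n$-fold products are within $O(n^{-1})$ of each other.

The rotation in Step 3 sends the $c$ orthonormal directions that define $t$ to a uniformly random frame $V$. Given $V$, it sends the $ck$ directions that define $Z_\perp$ to a uniformly random frame in the orthogonal complement of $V$. By (5), Proposition 6 applies with $c'=c$ and $k'=ck$. Hence the output is within $o(1)$ of $\mathbb P_1$ in total variation, uniformly in $s$.

*Uniform input.* We argue in the same way with Proposition 5(b). Now Proposition 6 applies with $c'=0$, $F=1$ and $k'=c(k+1)$. The output is within $o(1)$ of $\mathbb P_0$.

Suppose that an efficient test had advantage bounded away from zero for infinitely many $d$. Composing it with the reduction would then distinguish the sparse LWE samples from uniform ones, a contradiction. ∎

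### S3.1 Proof of Corollary 1

Suppose that an efficient $\hat u$ satisfies $\mathbb P(\|P\hat u\|\ge c_1)\ge c_1$ for a constant $c_1>0$ and infinitely many $d$. Consider the mixture model with $2n$ observations, $\mu=\Delta_0$ and $\alpha=d^{-\varepsilon/2}\sqrt{d/n}$. Theorem 1 applies to it, with $\varepsilon/4$ and $A+1$ in place of $\varepsilon$ and $A$. We construct a test that contradicts the theorem.

For each $j=0,\dots,n$, take the first $j$ observations, add $n-j$ fresh standard Gaussian points, and shuffle. Run the estimator on these points to obtain $u_j$. The test returns $1$ if, for some $j$,

$$\frac1n\sum_{i=n+1}^{2n}\langle u_j,X_i\rangle^2\le1-\frac L{\sqrt n}.\tag{9}$$

Under $\mathbb P_0$, the chi-squared tail bound shows that this has probability at most $(n+1)e^{-L^2/4}=o(1)$.

Under $\mathbb P_1$, the first $n$ observations contain at least $m$ inliers with probability tending to one. Condition on the inlier indicators, and let $j$ be the position of the $m$th inlier. For this $j$, the input of the estimator has exactly the law of the haystack model with $m$ inliers. Thus $\|Pu_j\|\ge c_1$ with probability at least $c_1-o(1)$.

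Given $V$ and such a $u_j$, the left side of (9) has variance $O(1/n)$ and mean

$$1-\alpha(1-\delta^2)\|Pu_j\|^2\le1-\tfrac34c_1^2\,\frac{d^{(1-\varepsilon)/2}}{\sqrt n}.$$

By Chebyshev's inequality, the test returns $1$ with probability at least $c_1-o(1)$. ∎

## S4 Proof of Proposition 1

Condition on $V$ and on the set of inliers. With probability tending to one, all points satisfy $\|X_i\|\le2\sqrt d$, all inliers satisfy $\|PX_i\|\le\delta L$, and all outliers satisfy $\|PX_i\|\ge n^{-2}$.

**Part (a).** Let $\theta_j=d^{-(j+2)\varepsilon/4}$, and let $K=O(1)$ be the first index with $\theta_K\le\delta$. Assign the points independently and uniformly to batches $0,\dots,K$, and condition on this assignment. With probability tending to one, each batch has $\bar m\{1+O(L/\sqrt m)\}$ inliers, where $\bar m=m/(K+1)$.

In batch $0$, the matrix $\sum_iX_iX_i^\top$ is within $O(\sqrt{nd})$ of its mean in operator norm, with probability tending to one. That mean is a multiple of the identity minus $(1+o(1))\bar mP$. Let $\hat V$ consist of the eigenvectors of the $c$ smallest eigenvalues. The Davis–Kahan theorem gives $\|(I-P)\hat V\|=O(d^{-\varepsilon})\le\theta_0$.

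Now suppose that $\|(I-P)\hat V\|\le\theta=\theta_j$ with $j<K$. Using batch $j+1$, put $y_i=\hat V^\top X_i$, $S=I-\hat V\hat V^\top$ and

$$V'=\hat V-\frac1{\bar m}\sum_iSX_i\,y_i^\top\,\mathbf 1\{|y_i|\le\theta L\}.$$

For an outlier, $SX_i$ is independent of $y_i$. Its summand therefore has mean zero and expected squared norm at most $d\theta^2L^2$.

For an inlier, $y_i$ has covariance at most $2\theta^2I_c$, so all inliers pass the truncation with probability tending to one. The untruncated summand has mean $-(1-\delta^2)SP\hat V$ and expected squared norm $O(d\theta^2)$.

Since $\|SP\hat V\|\le\theta$, Chebyshev's inequality gives, with probability tending to one,

$$V'=\hat V+SP\hat V+O(\theta L^2\sqrt{nd}/m)=P\hat V+O(\theta^2+\theta L^2d^{-\varepsilon}).$$

The second equality uses $\hat V+SP\hat V=P\hat V+\hat V\hat V^\top(I-P)\hat V$. After orthonormalizing $V'$, the error is at most $\theta_{j+1}$.

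After $K$ steps we have $\|(I-P)\hat V\|\le\delta$. Then $|\hat V^\top X_i|\le3\delta\sqrt d$ for inliers, and $|\hat V^\top X_i|\ge n^{-2}/2-2\delta\sqrt d$ for outliers. Thresholding at $n^{-3}$ separates the two groups.

**Part (b).** Return any unit vector $\hat u$ such that $|\langle\hat u,X_i\rangle|\le\delta L$ for at least $m$ indices. The columns of $V$ qualify, so such a vector exists.

Fix a $(\delta/\sqrt d)$-net of the unit sphere with at most $(3\sqrt d/\delta)^d$ points. Suppose that $\|(I-P)\hat u\|>\delta^{1/4}$. Then some net point $u$ has $\|(I-P)u\|\ge\delta^{1/4}/2$ and satisfies $|\langle u,X_i\rangle|\le2\delta L$ for $m$ indices. For a fixed such $u$, the events $|\langle u,X_i\rangle|\le2\delta L$ are independent, and each has probability at most $4L\delta^{3/4}$. Since $\delta\le n^{-6}$ and $m\ge3d$, a union bound gives probability at most

$$(3\sqrt d/\delta)^d\,(4nL\delta^{3/4})^m\le(3\sqrt d/\delta)^d\,\delta^{m/2}\le(3\sqrt{d\delta})^d\to0 .$$

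∎
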